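\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\NP}{\mathrm{NP}}

\title{The Exact Condition-Number Threshold in Sparse Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
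Axiotis and Sviridenko~\cite{AS21} conjectured that no polynomial-time
algorithm can match the best $k$-sparse value of a convex objective using
$O(k\kappa^{1-\gamma})$ nonzero coordinates, where $\kappa$ is the restricted
condition number and $\gamma>0$. Lin, Mirrokni, and Woodruff~\cite{LMW26}
proved this under the Small-Set Expansion Hypothesis. We prove it assuming only
$\mathrm{P}\neq\NP$, and we determine the threshold for least squares,
including its constant. For every fixed $\kappa>1$ and $C<1$, it is NP-hard to
find $x$ with
\[
  \norm{Ax-b}_2^2\leq\min_{\norm{z}_0\leq k}\norm{Az-b}_2^2+\eps
  \qquad\text{and}\qquad \norm{x}_0\leq C\kappa k,
\]
even when $I\preceq A^\top A\preceq\kappa I$. Conversely, a deterministic
polynomial-time algorithm meets the objective guarantee with any budget
$s\geq\kappa_{s+k}\,k$. The two bounds also match for every smaller budget.
Unless $\NP$ has quasipolynomial-time algorithms, the threshold is the same for
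$\kappa$ as large as $2^{(\log n)^{1-\delta}}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In sparse least squares we are given $A\in\mathbb{Q}^{m\times n}$,
$b\in\mathbb{Q}^m$, and a target sparsity $k$, and the objective is
$Q(x)=\norm{Ax-b}_2^2$. Exact minimization over $k$-sparse vectors is
NP-hard~\cite{Nat95}. One therefore permits more than $k$ coordinates and asks
for a vector $x$, as sparse as possible, such that
\begin{equation}
  Q(x)\leq\min_{\norm{z}_0\leq k}Q(z)+\eps .
  \label{eq:objective}
\end{equation}

The known guarantees depend on the restricted condition number $\kappa_r$, the
largest value of $\norm{Ah}_2^2$ on $r$-sparse unit vectors divided by the
smallest. Suppressing the index, $O(k\kappa)$ coordinates
suffice~\cite{LB20,AS21,AS22}. The best leading constant we know of is that of
Liu and Barber~\cite{LB20}, whose method works with any budget above
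$(2\kappa-1)k$.

Conjecture~27 of Axiotis and Sviridenko~\cite{AS21} states that, for every
$\gamma>0$, no polynomial-time algorithm achieves \eqref{eq:objective} with an
output sparsity $s=O(k\kappa_{s+k}^{1-\gamma})$. Lin, Mirrokni, and
Woodruff~\cite{LMW26} recently derived this from a randomized form of the
Small-Set Expansion Hypothesis (SSEH). Their theorem leaves two questions:
whether SSEH is needed, and where exactly the problem becomes hard.

\subsection{Our results}

We show that SSEH is not needed and that the threshold is $\kappa k$. To cover
smaller budgets as well, define the \emph{gain} of $x$ and the best $k$-sparse
gain by
\[
  g(x)=Q(0)-Q(x),\qquad g_k=\max_{\norm{z}_0\leq k}g(z).
\]
Then \eqref{eq:objective} says that $g(x)\geq g_k-\eps$. Call $A$
\emph{$\kappa$-conditioned} if $I\preceq A^\top A\preceq\kappa I$. Such a matrix
has full column rank and satisfies $\kappa_r\leq\kappa$ for every $r$.

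\begin{theorem}[Main theorem]
\label{thm:main}
Fix constants $\kappa>1$, $\alpha\in(0,1]$, $C\in(0,1)$, and $\eps>0$. Unless
$\mathrm{P}=\NP$, no polynomial-time algorithm, given a rational instance
$(A,b,k)$ with $A$ $\kappa$-conditioned, returns $x$ such that
\begin{equation}
  g(x)\geq\alpha g_k-\eps
  \qquad\text{and}\qquad
  \norm{x}_0\leq C\alpha\kappa k .
  \label{eq:main}
\end{equation}
Unless $\NP\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm does
so with probability at least $2/3$.
\end{theorem}

The restriction $C<1$ cannot be relaxed beyond rounding the budget to an
integer, even if only the restricted condition number is bounded.

\begin{theorem}[Matching algorithm]
\label{thm:algorithm}
There is a deterministic algorithm that takes rational $A,b$, a budget
$s\in[n]$, and a rational $\eps>0$, runs in time polynomial in their encoding
length, and returns an $s$-sparse vector $x$ such that
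\[
  g(x)\geq\min\Bigl\{1,\frac{s}{k\,\kappa_{s+k}}\Bigr\}\,g_k-\eps
\]
for every $k\geq1$ with $\kappa_{s+k}<\infty$. In particular,
\eqref{eq:objective} holds whenever $s\geq\kappa_{s+k}\,k$.
\end{theorem}

Thus $\rho k$ coordinates recover a $\min\{1,\rho/\kappa\}$ fraction of the best
$k$-sparse gain, and recovering a larger constant fraction is NP-hard. For
$\rho=1$, the optimal approximation ratio for best subset selection is
$1/\kappa$. The case $\alpha=1$ gives the conjecture.

\begin{corollary}
\label{cor:conjecture}
Let $\phi:[1,\infty)\to(0,\infty)$ be nondecreasing, with $\phi(\kappa)<\kappa$
for at least one $\kappa>1$. Unless $\mathrm{P}=\NP$, no polynomial-time
algorithm achieves \eqref{eq:objective} with an output sparsity
$s\leq k\,\phi(\kappa_{s+k})$, even for fixed $\eps$. For randomized algorithms
the same holds unless $\NP\subseteq\mathrm{BPP}$.
\end{corollary}

Conjecture~27 is the case $\phi(\kappa)=C'\kappa^{1-\gamma}$. The hypothesis
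of~\cite{LMW26} implies $\NP\not\subseteq\mathrm{BPP}$, so the corollary has a
weaker assumption and a stronger lower bound than the theorem there. The
threshold also persists when $\kappa$ grows with the number $n$ of columns.

\begin{theorem}[Growing condition numbers]
\label{thm:growing}
Fix $\delta\in(0,1)$, and let $\kappa(n)$ be a rational-valued function,
computable in time polynomial in $n$, with
$2\leq\kappa(n)\leq2^{(\log n)^{1-\delta}}$ for large $n$. Unless $\NP$ has
deterministic quasipolynomial-time algorithms, the deterministic statement of
Theorem~\ref{thm:main} holds with $\kappa=\kappa(n)$.
\end{theorem}

The hard matrices of~\cite{LMW26} have at most two nonzero entries per row,
while those behind Theorem~\ref{thm:main} may be dense. Two further reductions
treat sparse rows.

\begin{theorem}[Sparse rows]
\label{thm:rows}
\leavevmode
\begin{enumerate}
\item There is an absolute constant $c_1>0$ such that, for every sufficiently
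large fixed $\kappa$ and every fixed $\eps>0$, it is NP-hard to achieve
\eqref{eq:objective} with $\norm{x}_0\leq c_1k\kappa/\log^2\kappa$ on
$\kappa$-conditioned matrices with at most three nonzero entries per row.
\item Under the form of SSEH assumed in~\cite{LMW26}
(Hypothesis~\ref{hyp:sse}), no randomized polynomial-time algorithm achieves
\eqref{eq:main} with probability at least $2/3$ on $\kappa$-conditioned matrices
with at most two nonzero entries per row.
\end{enumerate}
\end{theorem}

We do not prove NP-hardness with two nonzero entries per row. We also do not
determine the threshold for $\kappa=n^{\Omega(1)}$; in that range we obtain only
a lower bound of order $k\kappa/\log^2n$ under the Projection Games Conjecture
(Section~\ref{sec:three}).

\subsection{Proof overview}

Let $P$ be the orthogonal projection onto a subspace $\mathcal E$, and let $c$
be a zero-one vector. Our hard instances have gain
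\[
  g(x)=2c^\top x-\norm{x}_2^2-(\kappa-1)\norm{(I-P)x}_2^2 .
\]
A zero-one vector that is close to $\mathcal E$ and supported where $c=1$ earns
about $1$ per coordinate. A vector orthogonal to $\mathcal E$ earns at most
$1/\kappa$ per coordinate. We need a subspace that offers the first rate in the
YES case and essentially only the second in the NO case.

We start from the subspace associated with a Smooth Label Cover
instance~\cite{GRSW16,BRS17}. Its vectors have one block $y_v$ per vertex. In
the YES case, it contains a vector all of whose blocks are standard basis
vectors. In the NO case, $\E_v\norm{y_v}_\infty$ is small compared with
$(\E_v\norm{y_v}_2^2)^{1/2}$. We show that this ratio decays exponentially under
tensor powers, which is what allows $\kappa$ to grow.

The subspace may still contain vectors concentrated on a few vertices. We make
them harmless by charging a price $(1+\eta)/\kappa$ for each nonzero coordinate.
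Optimizing coordinate by coordinate then bounds the net gain by a sum over
vertices, and each term has an upper bound that does not depend on the size of
$y_v$. A small set of vertices therefore contributes little.

It remains to encode a block $y$ so that basis vectors are profitable and vectors
with small $\norm{y}_\infty$ are not. The natural encoding is
$\sum_iy(i)(\chi_i-p)$, where the $\chi_i$ are bits of mean $p$. It fails on its
own: a spread-out $y$ gives a nearly Gaussian vector, whose positive part is
profitable when the variance $p\norm{y}_2^2$ is of a suitable order. We
therefore use $J$ geometrically decreasing values of $p$ at once. A basis vector
earns the same amount at all $J$ scales. A spread-out vector has the suitable
variance at only a few of them, so its total profit is at most a multiple of
$\norm{y}_2^2$ that is independent of $J$. We cancel that profit by appending
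copies of $y$ on which $c=0$. For large $J$, these copies are a negligible part
of the YES solution, so no constant factor is lost.

For the upper bound, consider a Lasso solution with penalty $\lambda$ and $s$
active coordinates. Let $\mu$ and $\beta$ be the extreme restricted eigenvalues.
No $k$-sparse vector improves on its objective value by more than
$k\lambda^2/\mu$, whereas refitting on the active coordinates improves it by at
least $s\lambda^2/\beta$. These amounts agree at $s=k\beta/\mu$.

\subsection{Related work}

Early accuracy-independent bounds had order $k\kappa^2$~\cite{SSZ10,JTK14}. Liu
and Barber~\cite{LB20} obtained $(2\kappa-1)k$ and showed it to be optimal within
their class of iterative thresholding methods. Axiotis and
Sviridenko~\cite{AS21,AS22} obtained $O(k\kappa)$ by adaptive regularization.
These algorithms handle general convex objectives, and the bound
in~\cite{AS21} needs smoothness only along $2$-sparse directions, so
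Theorem~\ref{thm:algorithm} does not subsume them. For $s=k$, approximation
ratios governed by restricted eigenvalues appear in~\cite{DK11,EKDN18}.
Refitting the Lasso is classical; see Belloni and Chernozhukov~\cite{BC13}, who
also bound the Lasso support through sparse eigenvalues. Our algorithmic
contribution is the choice of penalty and the sharp analysis.

Without reference to conditioning, sparse regression is hard to approximate
within $2^{(\log n)^{1-\delta}}$ unless $\NP$ has randomized
quasipolynomial-time algorithms~\cite{FKT15}. Theorem~\ref{thm:growing} covers
that range of factors. The closest earlier work is~\cite{LMW26}. As there, we
add a ridge term to a positive semidefinite form and reward mass through a
linear term. Section~\ref{sec:two} modifies their graph construction.

Smooth Label Cover is due to Khot~\cite{Kho02}. Its consistency subspace, and
the use of linear embeddings as dictatorship tests on it, come from Guruswami,
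Raghavendra, Saket, and Wu~\cite{GRSW16} and Bri\"et, Regev, and
Saket~\cite{BRS17}. Our tensor-power argument adapts the analytic proof of
parallel repetition by Dinur and Steurer~\cite{DS14}, including its use of
correlated sampling. Bhattiprolu~\cite{Bha26} recently used linear measurements
at many sparsity scales, in a different test, to prove hardness of subspace
distortion. We do not rely on the recently announced proof of the Unique Games
Conjecture~\cite{Ope26}.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are to base $2$, and numbers are encoded in binary.

\subsection{Smooth Label Cover}

An instance consists of a regular graph $G=(V,E)$, a label set $[R]$, and maps
$\pi_{ev},\pi_{ew}:[R]\to[R']$ for each edge $e=\{v,w\}$. A labeling
$\sigma:V\to[R]$ satisfies $e$ if $\pi_{ev}(\sigma(v))=\pi_{ew}(\sigma(w))$. We
write $e\sim v$ for a uniformly random edge at $v$.

\begin{theorem}[\cite{GRSW16}; see {\cite[Section~2]{BRS17}}]
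\label{thm:slc}
For every $\zeta>0$ there is an integer $t$ such that, for every $\xi>0$, there
is a polynomial-time reduction from 3SAT to instances with constant $R,R'$ and
the following properties.
\begin{enumerate}
\item For all $v$ and all $i\neq i'$, we have
$\Pr_{e\sim v}[\pi_{ev}(i)=\pi_{ev}(i')]\leq\xi$.
\item Every set $\pi_{ev}^{-1}(j)$ has at most $t$ elements.
\item If the formula is satisfiable (YES), some labeling satisfies all edges.
Otherwise (NO), every labeling satisfies at most a $\zeta$ fraction of them.
\end{enumerate}
\end{theorem}

We apply the theorem once, with the absolute constants
\begin{equation}
  \zeta=10^{-4},\qquad \xi=10^{-8}t^{-2}.
  \label{eq:base}
\end{equation}

\subsection{Restricted condition numbers}

Let $\beta_r$ and $\mu_r$ be the maximum and minimum of $\norm{Ah}_2^2$ over unit
vectors with $\norm{h}_0\leq r$. Then $\kappa_r=\beta_r/\mu_r$, with
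$\kappa_r=\infty$ if $\mu_r=0$. The quantity $\beta_r$ is nondecreasing in $r$,
and $\beta_1$ is the largest squared column norm of $A$. Note that
\[
  g(x)=2(A^\top b)^\top x-x^\top A^\top Ax .
\]
Our sharp lower bounds go through the following gap problem.

\begin{definition}
\label{def:gap}
Let $A$ be $\kappa$-conditioned. The instance $(A,b,k)$ is
\emph{$(\kappa,\eta)$-complete} if $g_k\geq(1-\eta)k$. It is
\emph{$(\kappa,\eta)$-sound} if
\[
  g(x)\leq\frac{1+\eta}{\kappa}\norm{x}_0+\eta k
  \qquad\text{whenever }\norm{x}_0\leq\kappa k .
\]
\end{definition}

\section{Label-Cover-to-regression construction}
\label{sec:construction}

Let $\kappa>1$ be the square of a rational number, and let $\eta$ be the
reciprocal of an integer at least $2$. Set
\begin{equation}
\begin{gathered}
  B=30\eta^{-2},\qquad J=90\eta^{-3},\qquad \theta=\eta^3/40,\qquad
  \ell=\lceil\log\kappa\rceil,\\
  \Lambda=2^{\ell+J+1},\qquad T=\lceil\log(\kappa\Lambda/\theta)\rceil,\qquad
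  p_j=2^{-\ell-j}\quad(j\in[J]).
\end{gathered}
\label{eq:parameters}
\end{equation}
In particular, $\ell+J\leq T=O(\log\kappa+\eta^{-3})$.

\subsection{The consistency subspace}

Given an instance from Theorem~\ref{thm:slc}, let $U\subseteq\R^{V\times[R]}$
consist of the vectors $y=(y_v)_{v\in V}$ such that
\begin{equation}
  \sum_{i\in\pi_{ev}^{-1}(j)}y_v(i)=\sum_{i\in\pi_{ew}^{-1}(j)}y_w(i)
  \qquad\text{for all }e=\{v,w\}\in E,\ j\in[R'].
  \label{eq:consistency}
\end{equation}
A vector $y$ in $\R^{V^T\times[R]^T}$, and in particular in $U^{\otimes T}$, has
one block $y_v\in\R^{[R]^T}$ for each $v\in V^T$. For every tensor power we use
the averaged inner product and norm
\[
  \langle y,y'\rangle_\av=\E_v\,y_v^\top y'_v,\qquad
  \norm{y}_\av^2=\E_v\norm{y_v}_2^2 .
\]

\subsection{The multiscale encoding}

Let $q$ be the least power of two with $q\geq\max\{R^T,2^{\ell+J}\}$, and put
$M=2^{-\ell}q^4$. Identify the labels in $[R]^T$ with distinct elements of
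$\F_q$. For $j\in[J]$, fix $S_j\subseteq\F_q$ of size $p_jq$, and let $\Omega_j$
consist of $2^j$ copies of the set of polynomials of degree at most three over
$\F_q$. For a label $i$ and a polynomial $\omega\in\Omega_j$, put
$\chi_i(\omega)=1$ if $\omega(i)\in S_j$, and $\chi_i(\omega)=0$ otherwise.

Under the uniform measure on $\Omega_j$, the $\chi_i$ are four-wise independent
bits of mean $p_j$. Since $|\Omega_j|=M/p_j$, each $\chi_i$ has exactly $M$ ones
on each $\Omega_j$.

Let $\Omega_0=[R]^T\times[BM]$, and let $\Omega$ be the disjoint union of
$\Omega_0,\ldots,\Omega_J$. Define the linear map $\Phi:\R^{[R]^T}\to\R^\Omega$ by
\[
  (\Phi y)_\omega=
  \begin{cases}
    y(i), & \omega\in\{i\}\times[BM]\subseteq\Omega_0,\\[2pt]
    \sum_iy(i)\bigl(\chi_i(\omega)-p_j\bigr), & \omega\in\Omega_j,\ j\geq1.
  \end{cases}
\]

\subsection{Quadratic construction and conditioning}

The regression variables are indexed by $V^T\times\Omega$. Let $P$ be the
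orthogonal projection onto
\[
  \mathcal E=\bigl\{(\Phi y_v)_{v\in V^T}:y\in U^{\otimes T}\bigr\}.
\]
Let $c$ equal $0$ on $V^T\times\Omega_0$ and $1$ elsewhere. The instance is
\begin{equation}
  A=P+\sqrt\kappa\,(I-P),\qquad b=A^{-1}c,\qquad k=(J+B)M|V|^T .
  \label{eq:instance}
\end{equation}

\begin{lemma}[Conditioning and size]
\label{lem:size}
The instance \eqref{eq:instance} is rational, $A$ is $\kappa$-conditioned, and
\begin{equation}
  g(x)=2c^\top x-\norm{x}_2^2-(\kappa-1)\norm{(I-P)x}_2^2 .
  \label{eq:gain}
\end{equation}
For a formula of size $N\geq2$, the matrix $A$ has $N^{O(T)}$ columns. The
instance can be built in time polynomial in $N^T$ and the encoding length of
$\sqrt\kappa$.
\end{lemma}

\begin{proof}
We have $A^\top A=I+(\kappa-1)(I-P)$ and $A^\top b=c$, which gives the
conditioning and \eqref{eq:gain}. Since $|V|R\leq N^{O(1)}$ and
$B,\,2^{\ell+J}\leq2^T$, both $q$ and $|V^T\times\Omega|$ are $N^{O(T)}$.
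Gaussian elimination gives a rational basis of $U$. Taking tensor products and
applying the injective map $\Phi$ to each block gives a rational basis of
$\mathcal E$. If $Z$ is the matrix of this basis, then
$P=Z(Z^\top Z)^{-1}Z^\top$.
\end{proof}

\section{Completeness and soundness}
\label{sec:gap}

This section proves the following statement about the instance
\eqref{eq:instance}.

\begin{theorem}[Reduction gap]
\label{thm:gap}
In the YES case, $g_k\geq(1-\eta)k$. In the NO case, every $x$ satisfies
\[
  \kappa\,g(x)\leq(1+\eta)\norm{x}_0+\eta k .
\]
Hence the instance is $(\kappa,\eta)$-complete in the first case and
$(\kappa,\eta)$-sound in the second.
\end{theorem}

\subsection{Completeness}

\begin{lemma}[YES-instance gain]
\label{lem:completeness}
In the YES case, $g_k\geq(1-\eta)k$.
\end{lemma}

\begin{proof}
If $\sigma$ satisfies all edges, then $(e_{\sigma(v)})_{v\in V}$ lies in $U$. Its
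$T$th tensor power $y\in U^{\otimes T}$ has a standard basis vector $e_{i(v)}$ in
each block $v\in V^T$. In block $v$, let $x$ equal $\chi_{i(v)}$ on
$\Omega_1,\ldots,\Omega_J$ and the indicator of $\{i(v)\}\times[BM]$ on
$\Omega_0$. Then $x$ is a zero-one vector with $k$ ones, and
$c^\top x=JM|V|^T$.

The difference $x_v-\Phi y_v$ vanishes on $\Omega_0$ and equals $p_j$ on
$\Omega_j$. Thus
\[
  \norm{(I-P)x}_2^2\leq|V|^T\sum_{j=1}^J|\Omega_j|\,p_j^2
  =M|V|^T\sum_{j=1}^Jp_j\leq\frac{M|V|^T}{\kappa}.
\]
By \eqref{eq:gain},
$g(x)\geq(J-B-1)M|V|^T\geq(1-3B/J)k=(1-\eta)k$.
\end{proof}

\subsection{Tensor powers of the consistency subspace}

Throughout this subsection the Label Cover instance is a NO instance. Define
two operators on $\R^{V\times[R]}$ by
\begin{align*}
  (Wy)_v(i)&=\E_{e=\{v,w\}\sim v}\
     \sum_{i':\,\pi_{ew}(i')=\pi_{ev}(i)}y_w(i'),\\
  (\Gamma y)_v(i)&=\sum_{i'\neq i}
     \Pr_{e\sim v}[\pi_{ev}(i')=\pi_{ev}(i)]\;y_v(i').
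\end{align*}
Both matrices have nonnegative entries, and both are symmetric because $G$ is
regular. Taking $j=\pi_{ev}(i)$ in \eqref{eq:consistency} and averaging over
$e\sim v$ gives
\begin{equation}
  y=(W-\Gamma)y\qquad\text{for all }y\in U .
  \label{eq:fixed-point}
\end{equation}
We will bound the tensor powers of $K=W+\Gamma$ on labelings.

In the next two lemmas, $v$ is a uniform vertex, and $e=\{v,w\}$ and
$e'=\{v,w'\}$ are independent uniform edges at $v$. For a labeling $\sigma$, let
\[
  I_e^\sigma=\pi_{ev}^{-1}\bigl(\pi_{ew}(\sigma(w))\bigr)
\]
be the set of labels of $v$ that agree with $\sigma(w)$ along $e$. This set has
at most $t$ elements. For fixed $v$, two given distinct labels both lie in it
with probability at most $\xi$.

\begin{lemma}[Two-neighbor agreement]
\label{lem:agreement}
Every labeling $\sigma$ satisfies
$\Pr[I_e^\sigma\cap I_{e'}^\sigma\neq\varnothing]\leq\nu:=4\zeta+t\sqrt\xi$.
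\end{lemma}

\begin{proof}
Fix $v$, and put $r_i=\Pr_e[i\in I_e^\sigma]$ and $r^\star(v)=\max_ir_i$.
Conditioned on $v$, the probability in question is at most
$X=\sum_ir_i^2=\E_e\sum_{i\in I_e^\sigma}r_i$. Since $\sum_ir_i\leq t$, Jensen's
inequality gives
\[
  X^2\leq\sum_{i,i'}r_ir_{i'}\Pr_e[i,i'\in I_e^\sigma]
  \leq\sum_ir_i^3+\xi t^2\leq r^\star(v)X+\xi t^2 .
\]
Hence $X\leq r^\star(v)+t\sqrt\xi$. Now let each vertex $v$ independently choose,
with equal probability, either $\sigma(v)$ or a label attaining $r^\star(v)$. In
expectation, this labeling satisfies at least a $\frac14\E_vr^\star(v)$ fraction
of the edges. Therefore $\E_vr^\star(v)\leq4\zeta$.
\end{proof}

\begin{lemma}[Vector-valued bound]
\label{lem:vector}
Let $(h^\tau)_\tau$ be a finite family of nonnegative vectors in
$\R^{V\times[R]}$ such that $\sum_\tau\norm{h_v^\tau}_1^2\leq1$ for every $v$.
Then $\sum_\tau\norm{Kh^\tau}_\av^2\leq1/4$.
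\end{lemma}

\begin{proof}
Put $a_\tau(v)=\norm{h_v^\tau}_1$. With these numbers fixed, $h^\tau$ ranges over
a product of simplices, and the convex function $\norm{Kh^\tau}_\av^2$ is largest
at an extreme point. We may therefore assume that
$h_v^\tau=a_\tau(v)e_{\sigma_\tau(v)}$ for labelings $\sigma_\tau$.

The entries in any column of $\Gamma$ are at most $\xi$ and sum to at most $t$.
Since $\Gamma$ acts on each block separately,
\begin{equation}
  \sum_\tau\norm{\Gamma h^\tau}_\av^2\leq\xi t .
  \label{eq:gamma-bound}
\end{equation}

For $W$, write $N_\tau=|I_e^{\sigma_\tau}\cap I_{e'}^{\sigma_\tau}|$. Then
\[
  \norm{Wh^\tau}_\av^2=\E\bigl[a_\tau(w)a_\tau(w')N_\tau\bigr],
  \qquad
  N_\tau\leq\one[N_\tau\geq1]+\binom{N_\tau}{2}.
\]
Given $v$ and $e$, the expectation of $\binom{N_\tau}{2}$ is at most $\xi t^2/2$.
Using $2a_\tau(w)a_\tau(w')\leq a_\tau(w)^2+a_\tau(w')^2$ and the symmetry between
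$e$ and $e'$, the binomial terms contribute at most $\xi t^2/2$ after summing
over $\tau$.

We bound the indicator terms by correlated sampling. Draw an infinite sequence of
independent pairs $(\tau,\rho)$, with $\tau$ uniform in the index set and $\rho$
uniform in $(0,1)$. Each vertex $w$ selects the first pair with
$\rho<a_\tau(w)^2$ and takes the label $\sigma_\tau(w)$. If all $a_\tau(w)$
vanish, it takes an arbitrary label. Let $m_\tau$ and $m'_\tau$ be the smaller
and the larger of $a_\tau(w),a_\tau(w')$. Since $\sum_\tau(m'_\tau)^2\leq2$, the
probability that $w$ and $w'$ select the same pair, with index $\tau$, is at
least $m_\tau^2/2$. Applying Lemma~\ref{lem:agreement} to the sampled labeling
gives
\[
  \sum_\tau\E\bigl[m_\tau^2\,\one[N_\tau\geq1]\bigr]\leq2\nu .
\]
By Cauchy--Schwarz,
$\sum_\tau\E\bigl[m_\tau m'_\tau\one[N_\tau\geq1]\bigr]\leq2\sqrt\nu$. Thus
$\sum_\tau\norm{Wh^\tau}_\av^2\leq2\sqrt\nu+\xi t^2/2$. Together with
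\eqref{eq:gamma-bound}, this yields
\[
  \sum_\tau\norm{Kh^\tau}_\av^2\leq4\sqrt\nu+3\xi t^2<\frac14,
\]
because \eqref{eq:base} gives $\nu=5\cdot10^{-4}$ and $\xi t^2=10^{-8}$.
\end{proof}

\begin{lemma}[Subspace soundness]
\label{lem:subspace}
Every $y\in U^{\otimes T}$ satisfies
$\E_{v\in V^T}\norm{y_v}_\infty\leq2^{-T}\norm{y}_\av$.
\end{lemma}

\begin{proof}
Call $F\in\R^{V^r\times[R]^r}$ a \emph{fractional labeling} if $F\geq0$ and every
block has $\ell_1$ norm at most one. We claim that every such $F$ satisfies
\begin{equation}
  \norm{K^{\otimes r}F}_\av\leq2^{-r}.
  \label{eq:repetition}
\end{equation}
This is trivial for $r=0$. For $r\geq1$, let $F^{v,i}$ be the slice of $F$ whose
first tensor index is $(v,i)\in V\times[R]$. For
$\tau\in V^{r-1}\times[R]^{r-1}$, define
\[
  h_v^\tau(i)=2^{r-1}|V|^{-(r-1)/2}\,\bigl(K^{\otimes(r-1)}F^{v,i}\bigr)(\tau)
  \geq0 .
\]
For each $v$, the sum $\sum_iF^{v,i}$ is a fractional labeling. By induction,
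\[
  \sum_\tau\norm{h_v^\tau}_1^2
  =4^{r-1}\Bigl\lVert K^{\otimes(r-1)}\sum_iF^{v,i}\Bigr\rVert_\av^2\leq1 .
\]
Lemma~\ref{lem:vector} now gives
$4^{r-1}\norm{K^{\otimes r}F}_\av^2=\sum_\tau\norm{Kh^\tau}_\av^2\leq1/4$, which is
\eqref{eq:repetition}.

Let $y\in U^{\otimes T}$. By \eqref{eq:fixed-point}, $y=(W-\Gamma)^{\otimes T}y$,
so $|y|\leq K^{\otimes T}|y|$ entrywise. Let $F$ be the indicator of one entry of
largest magnitude in each block of $y$. Since $K$ is symmetric,
\[
  \E_v\norm{y_v}_\infty=\langle F,|y|\rangle_\av
  \leq\langle K^{\otimes T}F,|y|\rangle_\av\leq2^{-T}\norm{y}_\av .\qedhere
\]
\end{proof}

\subsection{The multiscale inequality}

The net gain of a coordinate with $c=1$ will be bounded in terms of
\[
  \psi(u)=\max\{2u-\eta,\,-u^2\}.
\]
For all real $u$,
\begin{equation}
  \psi(u)\leq2u+1
  \qquad\text{and}\qquad
  \psi(u)\leq16\eta^{-3}u^4 .
  \label{eq:psi}
\end{equation}
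The first inequality holds because $(u+1)^2\geq0$. For the second, $\psi(u)>0$
forces $u>\eta/2$, and then $\psi(u)\leq2u\leq2u(2u/\eta)^3$.

\begin{lemma}[Net gain of one block]
\label{lem:multiscale}
For every $y\in\R^{[R]^T}$, the vector $u=\Phi y$ satisfies
\begin{equation}
  \sum_{\omega\in\Omega\setminus\Omega_0}\psi(u_\omega)
  -\sum_{\omega\in\Omega_0}\min\{1,u_\omega^2\}
  \leq\frac{M\Lambda}{\theta}\norm{y}_\infty .
  \label{eq:multiscale}
\end{equation}
\end{lemma}

\begin{proof}
Let $\E_j$ denote the average over $\Omega_j$. The first sum equals
$M\sum_{j=1}^Jp_j^{-1}\E_j\psi(u)$. Since $\E_ju=0$, the first inequality in
\eqref{eq:psi} gives
\begin{equation}
  \E_j\psi(u)\leq1 .
  \label{eq:cap}
\end{equation}
So the left side of \eqref{eq:multiscale} is at most
$M\sum_jp_j^{-1}\leq M\Lambda$. This proves the lemma when
$\norm{y}_\infty\geq\theta$.

Suppose that $0<\norm{y}_\infty<\theta$; the case $y=0$ is immediate. We show that
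the left side is nonpositive. The variables $\chi_i-p_j$ are four-wise
independent and centered, with second and fourth moments at most $p_j$. Hence
\[
  \E_ju^4\leq3p_j^2\norm{y}_2^4+p_j\theta^2\norm{y}_2^2 .
\]
Combining this with \eqref{eq:psi} and \eqref{eq:cap},
\[
  p_j^{-1}\E_j\psi(u)
  \leq\min\bigl\{p_j^{-1},\,49\eta^{-3}p_j\norm{y}_2^4\bigr\}
   +16\eta^{-3}\theta^2\norm{y}_2^2 .
\]
Put $z_j=7\eta^{-3/2}p_j\norm{y}_2^2$. The minimum above equals
$7\eta^{-3/2}\norm{y}_2^2\min\{z_j^{-1},z_j\}$. As $z_{j+1}=z_j/2$, we have
$\sum_j\min\{z_j^{-1},z_j\}\leq4$, whatever the value of $J$. Also
$16J\eta^{-3}\theta^2\leq1$ by \eqref{eq:parameters}. The first sum in
\eqref{eq:multiscale} is therefore at most
\[
  M\bigl(28\eta^{-3/2}+1\bigr)\norm{y}_2^2\leq BM\norm{y}_2^2 .
\]
Since $\norm{y}_\infty\leq1$, the second sum is exactly $BM\norm{y}_2^2$.
\end{proof}

\subsection{Soundness}

\begin{lemma}[NO-instance gain]
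\label{lem:soundness}
In the NO case, $\kappa\,g(x)\leq(1+\eta)\norm{x}_0+\eta k$ for every $x$.
\end{lemma}

\begin{proof}
Put $u=(\kappa-1)Px$. As $u\in\mathcal E$, there is $y\in U^{\otimes T}$ with
$u_v=\Phi y_v$ for all $v$. We have
$(\kappa-1)\norm{Px}_2^2=2u^\top x-\norm{u}_2^2/(\kappa-1)$, so \eqref{eq:gain}
can be rewritten as
\[
  \kappa\,g(x)=\sum_{i\in V^T\times\Omega}
     \Bigl(2\kappa x_i(c_i+u_i)-\kappa^2x_i^2-u_i^2\Bigr)
     -\frac{\norm{u}_2^2}{\kappa-1}.
\]
The $i$th summand equals $-u_i^2$ if $x_i=0$, and it is always at most
$(c_i+u_i)^2-u_i^2$. Subtract $1+\eta$ from each summand with $x_i\neq0$. The
result is at most $\psi(u_i)$ when $c_i=1$, and at most $-\min\{1,u_i^2\}$ when
$c_i=0$.

Write $Y=\norm{y}_\av$. The coordinates in $\Omega_0$ alone give
$\norm{u}_2^2\geq M|V|^TY^2$. Applying Lemma~\ref{lem:multiscale} to each block
and then Lemma~\ref{lem:subspace}, we obtain
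\begin{align*}
  \kappa\,g(x)-(1+\eta)\norm{x}_0
  &\leq M|V|^T\Bigl(\frac{\Lambda}{\theta}\,\E_v\norm{y_v}_\infty
        -\frac{Y^2}{\kappa}\Bigr)\\
  &\leq M|V|^T\Bigl(\frac{\Lambda\,2^{-T}}{\theta}\,Y-\frac{Y^2}{\kappa}\Bigr)
  \leq M|V|^T\,\frac{Y-Y^2}{\kappa},
\end{align*}
where the last step uses the choice of $T$. The right side is at most
$M|V|^T\leq\eta k$.
\end{proof}

Lemmas~\ref{lem:completeness} and~\ref{lem:soundness} together prove
Theorem~\ref{thm:gap}.

\section{Parameter selection and hardness}
\label{sec:hardness}

\subsection{Choosing the constants}

\begin{lemma}[Parameter selection]
\label{lem:decision}
Fix $\alpha,C,\eps$ as in Theorem~\ref{thm:main}. There is an $\eta$, the
reciprocal of an integer at least $2$, with the following property. If
$\kappa_0>1$ and $\kappa/(1+\eta)\leq\kappa_0\leq\kappa$, then one call to an
algorithm achieving \eqref{eq:main} distinguishes $(\kappa_0,\eta)$-complete
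instances from $(\kappa_0,\eta)$-sound instances. The call leaves $A$ unchanged.
\end{lemma}

\begin{proof}
Since $C<1$, we can choose $\eta$ and a rational $\rho$ such that
\[
  (1+\eta)^2C\alpha+\eta\leq\rho<\alpha(1-\eta).
\]
Choose an integer $L\geq1$ with $\eps/L^2<\alpha(1-\eta)-\rho$. Run the algorithm
on $(A,Lb,k)$, and divide its output by $L$. Scaling both $b$ and a solution by
$L$ multiplies the gain by $L^2$. So the resulting vector $x$ satisfies
$g(x)\geq\alpha g_k-\eps/L^2$ on the original instance.

If the instance is complete, then $g(x)>\rho k$. If it is sound, then
$\norm{x}_0\leq(1+\eta)C\alpha\kappa_0k\leq\kappa_0k$, and hence
$g(x)\leq((1+\eta)^2C\alpha+\eta)k\leq\rho k$. We decide by comparing the rational
numbers $g(x)$ and $\rho k$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eta$ from Lemma~\ref{lem:decision}, and let $\kappa_0>1$ be a rational
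square in $[\kappa/(1+\eta),\kappa]$. Apply the construction of
Section~\ref{sec:construction} with parameters $(\kappa_0,\eta)$. Here $T$ is a
constant, so the reduction takes deterministic polynomial time by
Lemma~\ref{lem:size}. By Theorem~\ref{thm:gap} and Lemma~\ref{lem:decision}, an
algorithm achieving \eqref{eq:main} decides 3SAT. A randomized algorithm does so
with its own success probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conjecture}]
Pick $\kappa>1$ with $\phi(\kappa)<\kappa$. On $\kappa$-conditioned matrices, the
algorithm would return at most $\phi(\kappa)k$ nonzero coordinates. Apply
Theorem~\ref{thm:main} with $\alpha=1$ and $C=\phi(\kappa)/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
Fix $\eta$ as before and an integer $D>1/\delta$. Given a formula of size $N$, put
$n=2^{\lceil\log N\rceil^D}$. Let $\sqrt{\kappa_0}$ be the largest multiple of
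$\eta/4$ that is at most $\sqrt{\kappa(n)}$. Then $\kappa_0>1$ and
$\kappa(n)/(1+\eta)\leq\kappa_0\leq\kappa(n)$.

Apply the construction with parameters $(\kappa_0,\eta)$. By
Lemma~\ref{lem:size}, the logarithm of its number of columns is
$O((\log N)^{1+D(1-\delta)})=o(\log n)$. For large $N$, we can thus pad to exactly
$n$ columns, replacing $A$ by $A\oplus I$ and $b$ by $(b,0)$. Using the new
coordinates only decreases the gain, so completeness and soundness are preserved.
Lemma~\ref{lem:decision} now decides 3SAT in time
$n^{O(1)}=2^{(\log N)^{O(1)}}$.
\end{proof}

\section{The matching algorithm}
\label{sec:algorithm}

For $\lambda\geq0$, a \emph{$\lambda$-Lasso solution} is a minimizer of
$Q(x)+2\lambda\norm{x}_1$. Write $c(x)=A^\top(b-Ax)$. The optimality conditions
are
\begin{equation}
  |c_i(x)|\leq\lambda
  \qquad\text{and}\qquad
  c_i(x)\,x_i=\lambda|x_i|
  \qquad\text{for all }i .
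  \label{eq:kkt}
\end{equation}
For rational data, an exact rational solution can be found in polynomial time,
since this is a convex quadratic program~\cite{KTK80}.

\begin{lemma}[Refitting]
\label{lem:refit}
Let $x$ be a $\lambda$-Lasso solution and let $0\leq\lambda'\leq\lambda$. Suppose
that $S\supseteq\supp(x)$ has size $s$ and that $|c_i(x)|\geq\lambda'$ for all
$i\in S$. Let $\hat x$ minimize $Q$ among vectors supported on $S$. If
$\kappa_{s+k}<\infty$, then
\[
  g(\hat x)\geq\min\Bigl\{1,\frac{s}{k\kappa_{s+k}}\Bigr\}\,g_k
  -\frac{s(\lambda^2-\lambda'^2)}{\beta_1}.
\]
\end{lemma}

\begin{proof}
Put $c=c(x)$, $\mu=\mu_{s+k}$, and $\beta=\beta_{s+k}$. For every $h$,
\[
  g(x+h)=g(x)+2c^\top h-\norm{Ah}_2^2 .
\]
Let $h$ equal $c/\beta$ on $S$ and zero elsewhere. This gives
\begin{equation}
  g(\hat x)\geq g(x)+s\lambda'^2/\beta .
  \label{eq:refit-lower}
\end{equation}
Next let $z$ be $k$-sparse and take $h=z-x$, which is $(s+k)$-sparse. Then
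$g(z)\leq g(x)+\sum_i(2c_ih_i-\mu h_i^2)$. By \eqref{eq:kkt}, the $i$th term is
nonpositive when $z_i=0$, and it is always at most $\lambda^2/\mu$. Thus
\begin{equation}
  g_k\leq g(x)+k\lambda^2/\mu .
  \label{eq:refit-upper}
\end{equation}
Comparing $x$ with $0$ in the Lasso objective shows that $g(x)\geq0$. Multiplying
\eqref{eq:refit-upper} by $\min\{1,s\mu/(k\beta)\}$ therefore makes its right side
at most $g(x)+s\lambda^2/\beta$. The claim follows from \eqref{eq:refit-lower} and
$\beta\geq\beta_1$.
\end{proof}

The Lasso path may have exponentially many pieces and may skip support sizes. We
find a suitable pair $(x,S)$ by bisection.

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Let $\lambda_0=\norm{A^\top b}_\infty$. If $\lambda_0=0$, return $0$, which
minimizes $Q$. Otherwise compute an unconstrained minimizer $x^0$ of $Q$, and
return it if it is $s$-sparse.

In the remaining case, we maintain $\lambda_-<\lambda_+$ and corresponding Lasso
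solutions $x^-,x^+$ such that
\[
  \norm{x^+}_0\leq s<\norm{x^-}_0 .
\]
Initially $(\lambda_-,x^-)=(0,x^0)$ and $(\lambda_+,x^+)=(\lambda_0,0)$. Each step
solves the Lasso at the midpoint and replaces the endpoint that keeps this
invariant. No monotonicity of the support size is needed.

Put $\Delta=\lambda_+-\lambda_-$. Since $x^0$ minimizes $Q$, optimality of $x^-$
gives $\norm{x^-}_1\leq\norm{x^0}_1$. By \eqref{eq:kkt},
\[
  \norm{A(x^--x^+)}_2^2=(x^--x^+)^\top\bigl(c(x^+)-c(x^-)\bigr)
  \leq\Delta\bigl(\norm{x^-}_1-\norm{x^+}_1\bigr)\leq\Delta\norm{x^0}_1 .
\]
Consequently $\norm{c(x^+)-c(x^-)}_\infty\leq(\beta_1\Delta\norm{x^0}_1)^{1/2}$.
Every $i\in\supp(x^+)\cup\supp(x^-)$ therefore satisfies
\[
  |c_i(x^+)|\geq\lambda_+-\Delta',
  \qquad\text{where }\Delta'=\Delta+(\beta_1\Delta\norm{x^0}_1)^{1/2}.
\]
After polynomially many steps, $2s\lambda_0\Delta'/\beta_1\leq\eps$. Extend
$\supp(x^+)$ to a set $S$ of size $s$ using indices from $\supp(x^-)$, and return a
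least-squares solution supported on $S$. Apply Lemma~\ref{lem:refit} to $x^+$ with
$\lambda'=\max\{0,\lambda_+-\Delta'\}$. Its error term is at most
$2s\lambda_0\Delta'/\beta_1\leq\eps$.
\end{proof}

\section{Matrices with sparse rows}
\label{sec:rows}

The objectives in this section are sums of squared affine forms with positive
rational weights. Such a weight $p/p'=pp'/p'^2$ is a sum of $O(1+\log(pp'))$
rational squares: expand $pp'$ in binary and write each power of two as one or
two squares. Each weighted form thus becomes a few rational rows with the same
support. This device is from~\cite[Lemma~3.2]{LMW26}.

\subsection{Three entries per row}
\label{sec:three}

A bipartite Label Cover instance has an edge set $E$, a left alphabet
$\Sigma\subseteq\{0,1\}^d$ with $d\geq1$, and a map $\pi_e:\Sigma\to\{0,1\}^d$ for
each edge $e=(u,v)$. A labeling $\sigma$ satisfies $e$ if
$\pi_e(\sigma(u))=\sigma(v)$. The \emph{value} is the largest fraction of edges
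that one labeling satisfies. By the PCP theorem and parallel
repetition~\cite{ALMSS98,Raz98}, for every fixed $\zeta'\in(0,1/2)$ it is NP-hard
to distinguish value $1$ from value at most $\zeta'$, with $d=O(\log(1/\zeta'))$.

\begin{lemma}[Flow reduction]
\label{lem:flow}
Let $L\geq1$ be an integer and put $h=2d+1$. In time polynomial in $|E|$, $2^d$,
and $\log L$, one can construct $(A,b,k)$ such that $A$ is
$(1+1040Lh^2)$-conditioned, has at most three nonzero entries per row, and has
the following properties.
\begin{enumerate}
\item If the value is $1$, then $Q(x)=k$ for some $k$-sparse $x$.
\item If the value is at most $(12Lh)^{-2}$, then $Q(x)\geq2k$ for every
$Lk$-sparse $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each edge $e$, form the binary tree whose nodes are the prefixes of the
concatenated strings $\pi_e(a)a$, for $a\in\Sigma$. Introduce a variable $x_e(w)$
for each node $w$, and write $x_e[a]$ for the variable at the leaf $\pi_e(a)a$.
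The nodes at depth $d$ are right labels. For $a'\in\{0,1\}^d$ not in the tree,
read $x_e(a')$ as $0$.

Choose a uniform edge $e=(u,v)$, a uniform edge $e'$ at $u$, and a uniform edge
$e''$ at $v$. Each of the three is uniform in $E$. Let $\mathcal R$ be the sum of
the squares of the following residuals:
\begin{align*}
  &x_e(\mathrm{root})-1,
  &&x_e(w)-\textstyle\sum_{w'\text{ child of }w}x_e(w')
     \quad(w\text{ not a leaf}),\\
  &x_e[a]-x_{e'}[a]\quad(a\in\Sigma),
  &&x_e(a')-x_{e''}(a')\quad(a'\in\{0,1\}^d).
\end{align*}
Set $k=h|E|$ and
\[
  Q(x)=\norm{x}_2^2+104Lh^2\,|E|\cdot\E\,\mathcal R .
\]
Each residual in the first line has at most three variables, and each variable
occurs in at most two of them. These residuals contribute at most
$6\norm{x}_2^2$ to the quadratic part of $|E|\cdot\E\mathcal R$. Those in the
second line contribute at most $4\norm{x}_2^2$. This proves the conditioning
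bound.

If $\sigma$ satisfies all edges, let $x_e$ indicate the path from the root to the
leaf of $\sigma(u)$. All residuals vanish, and $Q(x)=\norm{x}_0=k$.

Now suppose that the value is at most $(12Lh)^{-2}$ and that $\norm{x}_0\leq Lk$.
Call a triple $(e,e',e'')$ \emph{light} if each of $x_e,x_{e'},x_{e''}$ has at most
$6Lh$ nonzero entries. By Markov's inequality, this has probability at least
$1/2$. Call it \emph{consistent} if some $a$ has $x_{e'}[a]\neq0$ and
$x_{e''}(\pi_e(a))\neq0$. Let each vertex pick a random incident edge, and then a
random label of its own side whose variable in that edge's tree is nonzero, if
there is one. This labeling has expected value at least
$(6Lh)^{-2}\Pr[\text{light and consistent}]$. So the latter probability is at most
$1/4$, and with probability at least $1/4$ the triple is light and inconsistent.

For such a triple, cut the tree of $e$ at the nodes $a'$ with $x_{e''}(a')=0$ and
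at the leaves below the other nodes of depth $d$. By inconsistency, the value of
$x_e$ at each cut node equals a residual from the second line. Telescoping from
the root down to the cut writes $1$ as a signed sum of distinct residuals. At
most $2\norm{x_e}_0+1\leq13Lh$ of them are nonzero, so $\mathcal R\geq1/(13Lh)$ by
Cauchy--Schwarz. Hence $\E\mathcal R\geq1/(52Lh)$ and $Q(x)\geq2h|E|=2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rows}, part 1]
Take $L=\lceil c_1\kappa/\log^2\kappa\rceil$ and $\zeta'=L^{-3}$, so that
$h=O(\log L)$. If $c_1$ is small and $\kappa$ is large, then
$\zeta'\leq(12Lh)^{-2}$ and $1+1040Lh^2\leq\kappa$. Apply Lemma~\ref{lem:flow}, and
scale $b$ by a constant so that the gap between its two cases exceeds $\eps$.
\end{proof}

The Projection Games Conjecture~\cite{Mos15} implies NP-hardness for instances of
size $N$ with $\zeta'=N^{-\Omega(1)}$ and $d=O(\log N)$. Under that conjecture,
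Lemma~\ref{lem:flow} applies with $L=N^{\Omega(1)}$. It then rules out sparsity
$Lk$ on instances with $\kappa=n^{\Omega(1)}$, where
$L=\Omega(\kappa/\log^2n)$.

\subsection{Two entries per row}
\label{sec:two}

We use the hypothesis of~\cite{LMW26}, which follows the formulation of
Raghavendra, Steurer, and Tulsiani~\cite{RST12}.

\begin{hypothesis}[Randomized SSEH]
\label{hyp:sse}
For every $\eta'\in(0,1/2)$ there is a rational $\delta\in(0,\eta']$ for which no
randomized polynomial-time algorithm solves the following problem with
probability at least $2/3$. The input is a symmetric, nonnegative, rational
$n\times n$ matrix $W_G$ with unit row sums, where $k=\delta n$ is an integer. In
the YES case, some set $S$ of size $k$ has $\one_S^\top W_G\one_S\geq(1-\eta')k$.
In the NO case, every set $S$ of size $k$ has $\one_S^\top W_G\one_S\leq\eta'k$.
\end{hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm:rows}, part 2]
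Choose $\eta$ and a rational $\kappa_0$ as in Lemma~\ref{lem:decision}. Put
$\tau=\eta/(9\kappa_0^2)$ and $\eta'=\tau^3$. We may assume that $k\geq2$. Define
\[
  Q(x)=\norm{x-\one}_2^2+(\kappa_0-1)\sum_{u<v}(W_G^2)_{uv}(x_u-x_v)^2 .
\]
Then $A^\top b=\one$ and $A^\top A=\kappa_0I-(\kappa_0-1)W_G^2$. As
$0\preceq W_G^2\preceq I$, the matrix $A$ is $\kappa_0$-conditioned. It suffices to
show that the instance is $(\kappa_0,\eta)$-complete in the YES case and
$(\kappa_0,\eta)$-sound in the NO case.

In the YES case, Cauchy--Schwarz gives $\norm{W_G\one_S}_2^2\geq(1-\eta')^2k$.
Hence $g(\one_S)\geq(1-2\kappa_0\eta')k\geq(1-\eta)k$.

In the NO case, let $S=\supp(x)$ be nonempty with $|S|\leq\kappa_0k$, and let $Z$
be the principal submatrix of $W_G^2$ on $S$. By convexity,
$(\kappa_0-(\kappa_0-1)z)^{-1}\leq\kappa_0^{-1}+z$ for $z\in[0,1]$. Applying this
to the eigenvalues of $Z$,
\begin{equation}
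  g(x)\leq\one^\top\bigl(\kappa_0I-(\kappa_0-1)Z\bigr)^{-1}\one
  \leq\frac{|S|}{\kappa_0}+\norm{W_G\one_S}_2^2 .
  \label{eq:sse-gain}
\end{equation}
Let $X=S\cup\{v:(W_G\one_S)_v>\tau\}$, so that $|X|\leq2\kappa_0k/\tau$. We bound
the weight inside $X$ by padding or subsampling, as in~\cite[Section~4.3]{LMW26}.
If $|X|\leq k$, padding $X$ to size $k$ gives $\one_X^\top W_G\one_X\leq\eta'k$.
Otherwise, a uniform $k$-element subset of $X$ contains any given pair of
vertices with probability at least $k^2/(2|X|^2)$. In both cases,
\[
  \one_X^\top W_G\one_X\leq2(2\kappa_0/\tau)^2\eta'k=8\kappa_0^2\tau k .
\]
The entries of $W_G\one_S$ lie in $[0,1]$, sum to $|S|$, and are at most $\tau$
outside $X$. Therefore
\[
  \norm{W_G\one_S}_2^2\leq\tau|S|+\one_X^\top W_G\one_X
  \leq9\kappa_0^2\tau k=\eta k .
\]
With \eqref{eq:sse-gain}, this proves soundness.
\end{proof}

\end{document}
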